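\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\h}{\mathcal}
\newcommand{\HL}{\mathcal{H}^{\mathcal{L}}_{d,g,r}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cliff}{Cliff}

\title[Linear series on curves of high gonality]{Petri map, Brill--Noether varieties and linearly normal embeddings of arbitrary curves of relatively high gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be any smooth complex curve of genus $g$ and gonality $k$. We prove that the line bundles whose Petri map kills a nonzero tensor of rank at most $n$ have codimension at least $k/(An)$ in $\Pic^d(C)$, where $A$ is an absolute constant. Consequently the Gieseker--Petri theorem holds on every curve outside codimension $k^{2/3}/A$. On every Brill--Noether general curve it holds outside codimension $g/A$. We deduce that $W^r_d(C)$ is irreducible and normal of the expected dimension once $k$ exceeds a constant times $(r+1)\alpha\min(r+1,\alpha)$, where $\alpha=g-d+r$. This determines the fibres over all such curves of the moduli map of the Hilbert scheme of linearly normal curves, for every index of speciality.
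\end{abstract}
\maketitle

\section{Overview, preliminaries and set-up}

Let $\h{H}_{d,g,r}$ be the Hilbert scheme of smooth irreducible non-degenerate curves of degree $d$ and genus $g$ in $\PP^r$. Write $\HL$ for the union of its components with linearly normal general member, and put
$$\alpha=g-d+r,\qquad \rho=g-(r+1)\alpha .$$
The Modified Assertion of Severi predicts that $\HL$ is irreducible when $\rho\ge0$; see \cite{K2} and \cite[Question 2.3]{K3}. For index of speciality $\alpha\le3$ this was proved in \cite{BFK}, and Keem \cite{K2} found all the reducible cases with $\alpha\le3$. Keem's additional components lie over curves of special gonality or over multiple coverings. The method rests on Hurwitz spaces and Severi varieties, and so it stops at $\alpha=3$.

Up to projectivities, the linearly normal embeddings of a fixed curve $C$ form an open subset of $W^r_d(C)$. Hence a more basic question lies behind these results.
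\begin{quote}
For which curves $C$ do the theorems of Brill--Noether theory hold for $W^r_d(C)$? Is every failure in small codimension caused by a pencil of small degree?
\end{quote}
The theorems of Griffiths--Harris \cite{GH} and Gieseker \cite{Gi} concern a general curve. For an individual curve one has the theorems of H.~Martens \cite{HM}, Mumford \cite{Mu} and Keem \cite{K1}, extended by G.~Martens \cite{GM} and Coppens \cite{Co}. They describe the curves with $\dim W^r_d=d-2r-j$ for small $j$, whereas the expected dimension corresponds to $j=r(\alpha-1)$. In this paper we reach the expected dimension for all $r$ and $\alpha$, and we also control the Petri map, under a hypothesis on the gonality alone.

For $L\in\Pic^d(C)$, a \emph{relation} of $L$ is a nonzero element of the kernel of the Petri map
$$\mu_L:H^0(L)\otimes H^0(K_C-L)\longrightarrow H^0(K_C).$$
Its rank as a tensor is at least $2$. Let $P_n\subset\Pic^d(C)$ be the set of line bundles having a relation of rank at most $n$, and let $P=\bigcup_nP_n$ be the set where $\mu_L$ is not injective. We give the empty set codimension $g+1$. A curve is \emph{Brill--Noether general} if $h^0(L)h^1(L)\le g$ for every line bundle $L$ on it.

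\begin{thm}\label{petri}
There is an absolute constant $A$ with the following property. Let $C$ be a smooth curve of genus $g\ge2$ and gonality $k$, and let $d$ be any integer. Then
\begin{enumerate}
\item[(i)] $\codim P_n\ge k/(An)$ for every $n\ge2$;
\item[(ii)] $\codim P\ge k^{2/3}/A$;
\item[(iii)] $\codim P\ge g/A$ if $C$ is Brill--Noether general.
\end{enumerate}
\end{thm}

\begin{thm}\label{bn}
There is an absolute constant $A'$ with the following property. Let $r,\alpha\ge1$, and let $C$ be a smooth curve of genus $g\ge2$ and gonality $k$. Suppose that
\begin{equation}\label{hyp}
k\ge A'(r+1)\,\alpha\,\min(r+1,\alpha),
\end{equation}
or that $C$ is Brill--Noether general and $g\ge A'(r+1)\alpha$. Put $d=g+r-\alpha$. Then the scheme $W^r_d(C)$ is irreducible, normal and Cohen--Macaulay of dimension $\rho$. Its general element has exactly $r+1$ sections, and it is very ample if $r\ge\alpha+3$.
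\end{thm}

For fixed $n$ the order of growth in Theorem \ref{petri}(i) is optimal, and so is that of \eqref{hyp} for fixed $\alpha\ge2$; see Remark \ref{sharp}. We do not know whether the exponent $2/3$ can be raised to $1$ for all curves. The consequences for $\HL$ are drawn in Corollary \ref{hilb}. They do not give the Modified Assertion of Severi in the whole Brill--Noether range.

The proof compares two facts. First, on a family of tensors of constant rank, the Chern roots $x_i$ and $y_i$ of the two factors satisfy $x_1+y_1=x_2+y_2$. Second, if there are no relations of very small rank, the corresponding classes on a variety of flags of sections are algebraically independent in low degree. So the rank must drop in every large family of relations. We bound the loss of dimension at each drop and descend to rank two, where a relation is a pencil.

Chern classes were used to bound families of matrices of constant rank by Westwick \cite{We} and Ilic--Landsberg \cite{IL}. The independence statement is a Lefschetz theorem in the tradition of Fulton--Lazarsfeld \cite{FL} and Debarre \cite{De}, and like theirs it comes from the ampleness of the dual Picard bundle.

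The rest of this section fixes notation and treats rank two. In Section 2 we compute the low degree cohomology of the flag varieties. Section 3 contains the descent and the proof of Theorem \ref{petri}. Section 4 deals with $W^r_d(C)$ and $\HL$.

\medskip
We work over $\mathbb{C}$, with rational (co)homology, and we follow \cite{ACGH}. Projective bundles parametrize lines. Fix $C$ and $d$, and put
$$J=\Pic^d(C),\qquad \chi=d-g+1,\qquad \eps=|\chi|+1,\qquad c_n=\codim P_n .$$
The symbol $O(x)$ denotes a quantity bounded in absolute value by an absolute constant times $x$. For $L\in J$ we write
$$V_L=H^0(L),\qquad W_L=H^0(K_C-L),\qquad s(L)=\dim V_L+\dim W_L,$$
and we let $\nu(L)$ be the least rank of a relation of $L$.

Let $\h{L}$ be a Poincar\'e bundle on $C\times J$, trivial along one slice $\{z_0\}\times J$. Let $D$ be a sum of $f\gg0$ distinct points of $C$. Pushing $\h{L}(D)\to\h{L}(D)|_D$ forward to $J$ gives a map of vector bundles
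$$\phi:\h{E}\to\h{F},\qquad \operatorname{rk}\h{E}=f+\chi,\quad \operatorname{rk}\h{F}=f .$$
We also view $\phi$ as a linear form on $\h{E}\otimes\h{F}^*$. We use the following known facts; see \cite[Chapters II, IV, V, VII]{ACGH} and \cite{FL} for (1)--(4), and \cite{CM} for (5).

\begin{prop}\label{facts}
\begin{enumerate}
\item[(1)] The bundle $\h{E}^*$ is ample, and $\h{F}$ is a direct sum of algebraically trivial line bundles.
\item[(2)] After any base change, the kernels of $\phi$ and of its transpose are the direct images of $\h{L}$ and of $K_C\otimes\h{L}^{-1}$. In local trivializations, the differential of $\phi$ at $L$, evaluated on $\lambda\in V_L\otimes W_L$, is $\pm\mu_L(\lambda)\in H^0(K_C)=T_L^*J$.
\item[(3)] Let $\alpha\ge0$. Every component of $W^r_d$ has dimension at least $\rho$, and $W^r_d$ is Cohen--Macaulay if it has dimension $\rho$. If $h^0(L)=r+1$, then $T_LW^r_d=(\operatorname{Im}\mu_L)^\perp$.
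\item[(4)] $W^r_d$ is non-empty if $\rho\ge0$ and connected if $\rho\ge1$. In particular $k\le(g+3)/2$.
\item[(5)] If $h^0(N)\ge2$ and $h^1(N)\ge2$, then $\Cliff(N)=\deg N-2h^0(N)+2\ge k-3$.
\end{enumerate}
\end{prop}

By (2), the pairs $(L,[\lambda])$ with $\lambda$ a relation of $L$ of rank at most $n$ form a closed subset
$$\h{R}_n\subset\PP(\h{E}\otimes\h{F}^*).$$
Its image $P_n$ is therefore closed. We let $h=c_1(\h{O}(1))$ on $\h{R}_n$. Since $K_C\otimes\h{L}^{-1}$ is a normalized Poincar\'e bundle in degree $2g-2-d$, we are free to exchange the roles of $V_L$ and $W_L$.

\begin{lem}\label{linear}
Let $Z\subset J$ be irreducible and closed of codimension $c$. Let $L\in Z$ be general, and put $s=s(L)$.
\begin{enumerate}
\item[(i)] If $0\le j\le\min(h^0(L),h^1(L))$ and $L\notin P_j$, then $j(s-j)\le c$.
\item[(ii)] If $L\in P$ and $\nu=\nu(L)$, then $(\nu-1)(s-\nu+1)\le c$. In particular $\nu^2\le2c$ and $\nu\eps\le2c$, and $2s\le c$ if $\nu\ge5$.
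\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{facts}(3), $T_LZ$ annihilates the image of $\mu_L$. So $\ker\mu_L$ has codimension at most $c$. The tensors of rank at most $j$ form a cone of dimension $j(s-j)$, which meets this kernel only at $0$. This proves (i). For (ii), take $j=\nu-1$ and note that $s\ge2\nu+|\chi|$.
\end{proof}

\begin{lem}\label{two}
$c_2\ge k$.
\end{lem}

\begin{proof}
A relation of rank two says that a pencil in $|L|$ and a pencil in $|K_C-L|$ have the same moving part. Let $M$ be the line bundle of this base-point-free pencil. Then
$$L=M+D_1,\qquad K_C-L=M+D_2,\qquad D_1+D_2\in|K_C-2M|,$$
with $D_1,D_2$ effective. Fix $\delta=\deg M$ and $u=h^0(K_C-2M)\ge1$. By the base-point-free pencil trick, the tangent space to $G^1_\delta$ at the pencil has dimension $2\delta-g-2+u$; see \cite[IV.4.1]{ACGH}. The pair $(M,D_1+D_2)$ determines $L$ up to finitely many choices. So these $L$ depend on at most
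$$2\delta-g-3+2u=g-3-\Cliff(K_C-2M)$$
parameters. If $u\ge2$, this is at most $g-k$ by Proposition \ref{facts}(5).

If $u=1$, the bound reads $2\delta-g-1$. The divisor $D_1+D_2$ alone also determines $L$ up to finitely many choices, which gives the bound $2g-2-2\delta$. The mean of the two bounds is $(g-3)/2\le g-k$.
\end{proof}

\section{Cohomology of the varieties of flags of sections}

For $p,q\in\{0,1,2\}$, let $\Phi_{p,q}$ be the projective scheme parametrizing a line bundle $L\in J$ together with flags
$$V_1\subset\dots\subset V_p\subset V_L,\qquad W_1\subset\dots\subset W_q\subset W_L,\qquad \dim V_i=\dim W_i=i .$$
It is cut out, in the product over $J$ of flag bundles of $\h{E}$ and $\h{F}^*$, by the vanishing of $\phi$ on the subbundle $\h{V}_p\otimes\h{F}^*+\h{E}\otimes\h{W}_q$. Here $\h{V}_i$ and $\h{W}_i$ are the tautological bundles. Put
$$x_i=-c_1(\h{V}_i/\h{V}_{i-1}),\qquad y_i=-c_1(\h{W}_i/\h{W}_{i-1}).$$

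By a \emph{slice} we mean a general complete intersection $S\subset J$ of very ample divisors, or $J$ itself. We write $\Phi_{p,q}(S)$ for the preimage of $S$. A slice of dimension $m<c_n$ is disjoint from $P_n$.

\begin{lem}\label{smooth}
Let $S$ be a slice of dimension $m<c_{p+q}$. Then $\Phi_{p,q}(S)$ is smooth of pure dimension
$$m+(p-q)\chi-p^2-q^2+pq+\tbinom p2+\tbinom q2=m+O(\eps),$$
or it is empty. Moreover $\dim\big(\Phi_{p,q}(S)\times_S\Phi_{p,q}(S)\big)\le m+O(\eps)$.
\end{lem}

\begin{proof}
The displayed number is the expected dimension. We show that the defining section is transverse to zero over $J\setminus P_{p+q}$. The first assertion then follows from Bertini's theorem.

At a point of $\Phi_{p,q}$, choose complements $\h{E}_L=V_p\oplus E'$ and $\h{F}^*_L=W_q\oplus F'$. Suppose that
$$\lambda=\lambda_0+\lambda_1+\lambda_2\in (V_p\otimes W_q)\oplus(V_p\otimes F')\oplus(E'\otimes W_q)$$
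annihilates the image of the differential of the section. Moving $V_p$ in a direction $u:V_p\to E'$ gives $\phi((u\otimes1)\lambda_1)=0$. This holds for all $u$, so $\lambda_1\in V_p\otimes W_L$. Likewise $\lambda_2\in V_L\otimes W_q$. Hence $\lambda$ lies in $V_L\otimes W_L$ and has rank at most $p+q$. Moving $L$ now gives $\mu_L(\lambda)=0$. So $\lambda=0$ if $L\notin P_{p+q}$.

For the second assertion put $j=p+q\le4$, and stratify $J$ by $h^0$. Over a stratum with $h^0=a$ and $h^1=b$, the fibres of the fibre square have dimension at most
$$2pa+2qb\le j(a+b)+O(\eps).$$
If $\min(a,b)<j$, this is $O(\eps)$. Otherwise, a component of the stratum which meets $S$ is not contained in $P_j$. By Lemma \ref{linear}(i) it has codimension at least $j(a+b-j)$, in $J$ and hence in $S$.
\end{proof}

\begin{prop}\label{lef}
There is an absolute constant $A_0$ such that, for every slice $S$ of dimension $m<c_{p+q}$, the map from the polynomial ring
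$$H^*(J)[x_1,\dots,x_p,y_1,\dots,y_q]\longrightarrow H^*(\Phi_{p,q}(S))$$
is bijective in degrees at most $m-A_0\eps$.
\end{prop}

\begin{proof}
We use induction on $p+q\le4$, and say ``in the range'' for ``in degrees up to $m-O(\eps)$''. For $p=q=0$ the statement is the Lefschetz hyperplane theorem. Otherwise we may assume $p\ge1$, by symmetry. Put
$$T=\Phi_{p-1,q}(S),\qquad M=T\times_J\PP(\h{E}),\qquad Y=T\times_J\Phi_{1,0}\subset M .$$

\emph{Step 1: the cohomology of $Y$.} By Proposition \ref{facts}(1), $\Phi_{1,0}$ is the intersection of $f$ ample divisors in $\PP(\h{E})$. So its complement is a union of $f$ affine open sets.

Let $U\subset\PP(\h{E})$ be affine and open, and let $\pi:M_U\to U$ be its preimage in $M$. The sheaf $R^i\pi_*\mathbb{Q}$ is supported where the fibres have dimension at least $i/2$. By Artin's theorem, a constructible sheaf on an affine variety has no cohomology above the dimension of its support \cite[Theorem 3.1.13]{Pos}. The Leray spectral sequence therefore gives $H^i(M_U)=0$ for
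$$i>\dim (T\times_ST)+f+\chi-1 .$$
By Mayer--Vietoris, $H^i(M\setminus Y)=0$ for $i>\dim (T\times_ST)+2f+\chi-2$. Now $M$ is smooth and projective of dimension $\dim T+f+\chi-1$. So Lefschetz duality gives
$$H^i(M,Y)=0\qquad\text{for } i<2\dim T-\dim (T\times_ST)+\chi .$$
By Lemma \ref{smooth}, $H^*(M)\to H^*(Y)$ is bijective in the range. As $f\gg0$, the cohomology of $Y$ in the range is the polynomial ring over $H^*(T)$ on the class $x'=c_1(\h{O}_{\PP(\h{E})}(1))$. If $p=1$, then $Y=\Phi_{1,q}(S)$ and we are done.

\emph{Step 2: the case $p=2$.} Here $Y$ parametrizes $L\in S$, two lines in $V_L$, and a flag in $W_L$. In the range,
$$H^*(Y)=H^*(J)[x,x',y_1,\dots,y_q],$$
and the involution exchanging the two lines exchanges $x$ and $x'$.

Let $G$ parametrize $L\in S$, a plane $V_2\subset V_L$, and a flag in $W_L$. Put $\widetilde Y=\PP(\h{V}_2)\times_G\PP(\h{V}_2)$. The equivariant map $\widetilde Y\to Y$ restricts to a homeomorphism between the complements of the fixed loci. The fixed loci have no anti-invariant cohomology. Hence
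$$H^*(Y)^-\cong H^*(\widetilde Y)^-=(x-x')\,H^*(G),$$
which is a free $H^*(G)$-module of rank one. On this module $x+x'$ and $xx'$ act as the two Chern classes of $\h{V}_2^*$.

The anti-invariant polynomials are the products of $x-x'$ with the symmetric ones. So in the range, $H^*(G)$ is the polynomial ring over $H^*(J)$ on these two Chern classes and the $y_i$. The statement for $\Phi_{2,q}(S)=\PP(\h{V}_2)$ follows from the projective bundle formula.
\end{proof}

\begin{lem}\label{push}
Let $S$ be a slice of dimension $m<c_2$, and let $i\ge0$.
\begin{enumerate}
\item[(i)] The push-forward of $x_2^i$ under $\Phi_{2,0}(S)\to\Phi_{1,0}(S)$ lies in the image of $H^*(J)+x_1H^*(J)$.
\item[(ii)] The push-forward of $(x_1+y_1)y_1^i$ under $\Phi_{1,1}(S)\to\Phi_{1,0}(S)$ lies in the image of $H^*(J)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{smooth}, $\Phi_{2,0}(S)$ is the zero scheme of a regular section of $\h{F}\otimes\h{O}(1)$ on the bundle $\PP(\h{E}/\h{V}_1)$ over $\Phi_{1,0}(S)$. So the class in (i) is a homogeneous part of $c(\h{F})c(\h{E})^{-1}(1-x_1)$.

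Similarly $\Phi_{1,1}(S)$ is the zero scheme of a regular section of $(\h{E}/\h{V}_1)^*\otimes\h{O}(1)$ on the bundle $\PP(\h{F}^*)$ over $\Phi_{1,0}(S)$. The product of its class with $x_1+y_1$ is the top Chern class of $\h{E}^*\otimes\h{O}(1)$. That class is pulled back from the bundle $\PP(\h{F}^*)$ over $J$, which gives (ii).
\end{proof}

\section{Descent on the rank and the codimension of $P_n$}

Both steps of the descent use the following construction. Let $X^\circ\subset\h{R}_\nu\setminus\h{R}_{\nu-1}$ be locally closed of pure dimension. The two factors of the tautological tensor span vector bundles $\h{S}\subset\h{E}$ and $\h{T}\subset\h{F}^*$ of rank $\nu$ on $X^\circ$, with fibres in $V_L$ and $W_L$. The inverse of the tensor is a perfect pairing
$$\h{S}\otimes\h{T}\to\h{O}(-1).$$

Let $\Sigma\to X^\circ$ be the bundle of flags $V_1\subset V_2\subset\h{S}$. It has dimension $\dim X^\circ+2\nu-3$. Choose a Hermitian metric on $\h{E}$, and write such a flag as $l_1\subset l_1\oplus l_2$ with $l_1\perp l_2$. Let $l_i'\subset\h{T}$ be the annihilator of the orthogonal complement of $l_i$ in $\h{S}$. The lines $l_1',l_2'$ are distinct, and $l_i\otimes l_i'\cong\h{O}(-1)$ as topological line bundles. The flags $l_1\subset l_1\oplus l_2$ and $l_1'\subset l_1'\oplus l_2'$ define a continuous map
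$$\sigma:\Sigma\to\Phi_{2,2}$$
over $J$. Keeping the names $x_i,y_i$ for the pulled back classes, we have
\begin{equation}\label{key}
x_1+y_1=h=x_2+y_2\qquad\text{in }H^2(\Sigma).
\end{equation}

In ranks three and four the variety $\Phi_{2,2}(S)$ need not be smooth. There we use the four classes two at a time.

\begin{prop}\label{low}
For $\nu=3,4$ we have $c_{\nu-1}\le8c_\nu+O(\eps)$.
\end{prop}

\begin{proof}
Put $c=c_\nu$ and $m=c_{\nu-1}-1$. We may assume $m>c$. Choose an irreducible closed $X\subset\h{R}_\nu$ which is generically finite onto a component of $P_\nu$ of codimension $c$. Let $S$ be a slice of dimension $m$, and let $X^\circ$ be its preimage in $X$. Then $X^\circ$ is projective of pure dimension $m-c$, and all its tensors have rank $\nu$. So $\Sigma$ is compact. Consider the homology class
$$\eta=(x_1+y_1)(x_1+y_2)\,x_2^{\nu-3}\cap[\Sigma].$$
Let $\tau:\Sigma\to\Phi_{1,0}(S)$ be the map given by $l_1$. We identify homology and cohomology on the smooth projective varieties $\Phi_{p,q}(S)$ with $p+q\le2$.

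\emph{The class $Q=\tau_*\eta$ is nonzero.} By \eqref{key}, $\eta=h(h+x_1-x_2)x_2^{\nu-3}\cap[\Sigma]$. The fibres of $\Sigma\to\PP(\h{S})$ are projective spaces of dimension $\nu-2$, so $\eta$ pushes forward to $-h\cap[\PP(\h{S})]$. If $\theta$ is a very ample class on $J$, it follows that
$$\int x_1^{\nu-1}\theta^{m-c-1}Q=-\int_{X^\circ}h\,\theta^{m-c-1}.$$
The class $\theta^{m-c-1}$ cuts out a non-empty curve in $X^\circ$ which is finite over $J$. On this curve $\h{S}^*$ and $\h{T}^*$ are ample, by Proposition \ref{facts}(1) applied to $\h{L}$ and to $K_C\otimes\h{L}^{-1}$. Since $\nu h=c_1(\h{S}^*)+c_1(\h{T}^*)$, the last integral is positive.

\emph{Comparison of degrees.} Let $N\ge0$ satisfy $2(c+N)+A_1\eps\le m$. Here $A_1$ is an absolute constant, large enough for all the classes below to lie in the range of Proposition \ref{lef}. Each of them is then a unique polynomial, and it has a degree in $x_1$. By \eqref{key},
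$$x_1^NQ=\tau_*\big((x_2-y_1+y_2)^N\cap\eta\big).$$
The left side has degree at least $N$ in $x_1$. Expand the right side into monomials $x_2^{i}y_1^{j}y_2^{l}$. In each monomial some exponent is at least $N/3$.

\begin{enumerate}
\item[(a)] Suppose $i\ge N/3$. Push $y_1^jy_2^l\cap\eta$ forward to $\Phi_{2,0}(S)$. The result has cohomological degree at most $2(c+2N/3)+O(\eps)$. So it is a polynomial in $x_1,x_2$ of degree at most $c+2N/3+O(\eps)$ in $x_1$. Multiply it by $x_2^i$ and push forward to $\Phi_{1,0}(S)$. By Lemma \ref{push}(i), this raises the degree in $x_1$ by at most one.
\item[(b)] Suppose $j\ge N/3$. Factor $\tau$ through the map $\Sigma\to\Phi_{1,1}(S)$ given by $(l_1,l_1')$. First push forward $x_2^{i+\nu-3}y_2^l(x_1+y_2)\cap[\Sigma]$, obtaining a polynomial of degree at most $c+2N/3+O(\eps)$ in $x_1$. Then multiply by $(x_1+y_1)y_1^j$ and apply Lemma \ref{push}(ii).
\item[(c)] Suppose $l\ge N/3$. Argue as in (b), with $(l_1,l_2')$ in place of $(l_1,l_1')$.
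\end{enumerate}
In every case the degree in $x_1$ is at most $c+2N/3+O(\eps)$. Hence every admissible $N$ satisfies $N\le3c+O(\eps)$, and so $m\le8c+O(\eps)$.
\end{proof}

Repeating this argument in higher rank would lose a constant factor at each step. To avoid this we allow the rank to drop on the slice, and we measure the drop inside $\Phi_{2,2}$.

A \emph{minimal family of rank $\nu$} is an irreducible closed set $X\subset\h{R}_\nu$ whose image $Z\subset J$ satisfies, for general $L\in Z$,
$$\nu(L)=\nu\qquad\text{and}\qquad \dim X-\dim Z\le s(L).$$
For such a family we put $e(X)=g-\dim X$ and $s(X)=s(L)$. Thus
\begin{equation}\label{ec}
e(X)\le\codim Z\le e(X)+s(X).
\end{equation}
If $\nu\ge5$, Lemma \ref{linear}(ii) and \eqref{ec} give
\begin{equation}\label{es}
0<\codim Z\le2e(X),\qquad (\nu-2)\,s(X)\le e(X)+(\nu-1)^2 .
\end{equation}

\begin{prop}\label{high}
Let $X$ be a minimal family of rank $\nu\ge5$, and suppose that $c_4>2e(X)+A_0\eps+1$. Then there is a minimal family $X'$ of rank $\nu'$, with $5\le\nu'<\nu$, such that
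$$e(X')\le e(X)+\min(\nu-\nu',2)\,s(X').$$
\end{prop}

\begin{proof}
Suppose that there is no such $X'$. Let $Z$ be the image of $X$. Put $e=e(X)$, $c=\codim Z$ and $t=c-e$. Let $S$ be a slice of dimension $m=c_4-1$. By \eqref{es}, $m\ge c$.

Put $\Phi=\Phi_{2,2}(S)$, which is smooth and projective of dimension $m-2$. Let $\Phi_Z\subset\Phi$ be the preimage of $Z$. Let $X^\circ$ be the locus of tensors of rank $\nu$ in $X$ lying over $S$. The corresponding space $\Sigma$ has dimension
$$N=m-e+2\nu-3,$$
and $\sigma$ maps it to $\Phi_Z$.

\emph{Step 1: the boundary.} Let $B\subset\Phi_Z$ be the set of points $(L,V_\bullet,W_\bullet)$ for which there exist subspaces
$$V_2\subset\widehat V\subset V_L,\qquad W_2\subset\widehat W\subset W_L,\qquad \dim\widehat V=\dim\widehat W=\nu,$$
and a relation in $\widehat V\otimes\widehat W$ of rank less than $\nu$. This set is the image of a projective variety, so it is Zariski closed. It lies over $P_{\nu-1}$.

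The map $\sigma$ is proper over $\Phi_Z\setminus B$. Indeed, take a sequence in $\Sigma$ with no convergent subsequence, whose image in $\Phi_Z$ converges. After passing to a subsequence, its tensors converge in $X$ to a relation of rank less than $\nu$. The fibres of $\h{S}$ and $\h{T}$ then converge to spaces $\widehat V$ and $\widehat W$ as above. So the limit of the images lies in $B$.

\emph{Step 2: $\dim B\le N-2$.} Partition $P_{\nu-1}\setminus P_4$ into finitely many irreducible locally closed sets $Z'$ on which the following numbers are constant:
$$a=h^0(L),\qquad b=h^1(L),\qquad \nu'=\nu(L),\qquad t'=\dim(\h{R}_{\nu'})_L .$$
This is done before choosing $S$, so $S$ meets each $Z'$ properly. Put $s'=a+b$ and $j=\min(\nu-\nu',2)$. Over the closure of $Z'$, choose a minimal family $X'$ of rank $\nu'$ with
$$\dim X'=\dim Z'+\min(t',s').$$

The fibre of $B$ over $L\in Z'$ has dimension at most $2s'-6$, the dimension of the whole fibre of $\Phi_{2,2}$. If $\nu'=\nu-1$ there is a second bound. In that case the relation in the definition of $B$ has rank exactly $\nu-1$, and it depends on at most $t'$ parameters. Its first factor spans a hyperplane of $\widehat V$, which $V_2$ must meet. So the flag $V_\bullet$ depends on at most $(\nu-2)+(a-2)+1$ further parameters, and similarly for $W_\bullet$. The fibre therefore has dimension at most $t'+s'+2\nu-6$.

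In both cases, the part of $B$ over $Z'\cap S$ has dimension at most
$$m-e(X')+js'+2\nu-6 .$$
We have assumed $e(X')>e+js'$, so this is less than $N-2$.

\emph{Step 3: a class that vanishes.} By Step 1, the fundamental class of $\Sigma\setminus\sigma^{-1}(B)$ pushes forward to the Borel--Moore homology of $\Phi_Z\setminus B$. By Step 2, the restriction map
$$H_i(\Phi_Z)\to H_i^{BM}(\Phi_Z\setminus B)$$
is bijective for $i\ge2N-2$. We thus obtain a class $\zeta\in H_{2N}(\Phi_Z)$, and \eqref{key} gives
$$(x_1+y_1-x_2-y_2)\cap\zeta=0 .$$
The image of $\zeta$ in $\Phi$ is Poincar\'e dual to a class of degree $2(e-2\nu+1)$. This class and its product with $x_1+y_1-x_2-y_2$ have degree at most $2e\le m-A_0\eps$. Now $x_1+y_1-x_2-y_2$ is not a zero divisor in $H^*(J)[x_1,x_2,y_1,y_2]$. By Proposition \ref{lef}, the image of $\zeta$ in $H_{2N}(\Phi)$ is zero.

\emph{Step 4: it does not vanish.} Let $S'\subset S$ be a slice of dimension $c$. It meets $Z$ transversally in a non-empty finite set of general points $L_i$, none of which lies in $P_{\nu-1}$. Each fibre $X_{L_i}$ is projective of pure dimension $t$ and is contained in $X^\circ$.

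The cohomology class of $S'$ in $S$ is supported on $S'$. So its pull-back to $\Phi_Z$ comes from a compactly supported class on $\Phi_Z\setminus B$, and we may evaluate on $\Sigma$. The class $x_1^{\nu-1}x_2^{\nu-2}$ has degree one on the fibres of $\Sigma\to X^\circ$. Using \eqref{key}, we find
$$\int_\zeta[S']\;x_1^{\nu-1}x_2^{\nu-2}\,(x_1+y_1)^t=\sum_i\int_{X_{L_i}}h^t>0 .$$
The integrand is the restriction of a class on $\Phi$, so this contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{petri}]
Let $Z\subset P$ be irreducible and closed of codimension $c$, and let $\nu_0=\nu(L)$ for general $L\in Z$. Let $\beta$ be the maximum of $\min(h^0,h^1)$ on $J$. We claim that
\begin{equation}\label{claim}
k=O(\nu_0c)\qquad\text{and}\qquad k=O(c+\nu_0\beta).
\end{equation}
By Lemma \ref{two} and Proposition \ref{low},
$$k\le c_2\le64c_4+O(\eps).$$
Also $\eps\le c$ by Lemma \ref{linear}(ii). So it suffices to prove \eqref{claim} with $c_4$ in place of $k$. If $\nu_0\le4$, then $c_4\le c$ and there is nothing more to prove.

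Let $\nu_0\ge5$. Start with a minimal family of rank $\nu_0$ which is generically finite onto $Z$. It has $e=c$. Apply Proposition \ref{high} as long as its hypothesis holds. The rank decreases and stays at least $5$. So after fewer than $\nu_0$ steps we reach a minimal family $X_*$ with
\begin{equation}\label{stop}
c_4\le2e(X_*)+A_0\eps+1 .
\end{equation}

Consider one step, from a family with invariants $(\nu,e)$ to one with invariants $(\nu',e',s')$. Put $j=\min(\nu-\nu',2)$. We have $e'\le e+js'$, and $(\nu'-2)s'\le e'+\nu'^2$ by \eqref{es}. Hence
$$(\nu'-2-j)\,e'\le(\nu'-2)\,e+j\nu'^2 .$$
If $j=2$, then $\nu'-2\le\nu-4$. If $j=1$, multiply by $(\nu'-4)/(\nu'-3)$ and use $(\nu'-2)(\nu'-4)\le(\nu'-3)^2$ and $\nu'-3=\nu-4$. In both cases
$$(\nu'-4)\,e'\le(\nu-4)\,e+2\nu'^2 .$$
Summing over the steps and using $\nu_0^2\le2c$, we get
$$e(X_*)\le\nu_0c+\nu_0^3\le3\nu_0c .$$
On the other hand $s'\le2\beta+\eps$ at every step, so that
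$$e(X_*)\le c+2\nu_0(2\beta+\eps)\le5c+4\nu_0\beta .$$
Together with \eqref{stop}, these two bounds prove \eqref{claim}.

We now deduce the theorem; there is nothing to prove for an empty locus. Taking for $Z$ a component of $P_n$ gives $\nu_0\le n$, which proves (i). Taking for $Z$ a component of $P$ and using $\nu_0\le\sqrt{2c}$ gives $k=O(c^{3/2})$, which proves (ii). If $C$ is Brill--Noether general, then $k\ge g/2$ and $\beta\le\sqrt g$. Since $c\le g$, the second bound in \eqref{claim} gives $g=O(\sqrt{cg})$, which proves (iii).
\end{proof}

\section{Existence and irreducibility for $W^r_d(C)$ and the fibres of $\HL$}

\begin{proof}[Proof of Theorem \ref{bn}]
Put $N=(r+1)\alpha$ and $n=\min(r+1,\alpha)$. If $A'$ is large enough, either hypothesis implies $\rho\ge1$. By Theorem \ref{petri}(i) or (iii), it also implies
$$\codim P_{n+1}>N+1 .$$

Let $Z\subset W^r_d$ be irreducible and closed of codimension at most $N+1$ in $J$, and let $L\in Z$ be general. Then $L\notin P_{n+1}$. As in Lemma \ref{linear}, $\mu_L$ has rank at most $N+1$.

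Suppose that $h^0(L)\ge r+2$. Choose subspaces of $V_L$ and $W_L$ of dimensions $r+2$ and $\alpha+1$. Their tensor product has dimension greater than $N+1$, so it contains a relation. This relation has rank at most $n+1$, a contradiction. Hence $h^0(L)=r+1$. Every tensor in $V_L\otimes W_L$ now has rank at most $n$, so $\mu_L$ is injective. Thus $W^r_d$ is smooth of dimension $\rho$ at $L$.

By Proposition \ref{facts}(3), this applies to every component of $W^r_d$. So $W^r_d$ is Cohen--Macaulay of dimension $\rho$. It then applies to every subvariety of codimension one in $W^r_d$. So $W^r_d$ is normal by Serre's criterion. Being non-empty and connected, it is irreducible.

Finally let $r\ge\alpha+3$. After enlarging $A'$, what we have proved applies also to the pair $(r-1,\alpha+1)$. So $\dim W^{r-1}_{d-2}=g-r(\alpha+1)$. A line bundle with $r+1$ sections which is not very ample has the form $L'+z_1+z_2$, with $L'\in W^{r-1}_{d-2}$ and $z_1,z_2\in C$. Such bundles depend on at most
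$$g-r(\alpha+1)+2=\rho-(r-\alpha-2)<\rho$$
parameters.
\end{proof}

Recall that every component of $\h{H}_{d,g,r}$ has dimension at least
$$3g-3+\rho+\dim\PP\mathrm{GL}(r+1).$$
When $\rho\ge0$, exactly one component dominates $\h{M}_g$. It is called the principal component; see \cite[\S1]{K2}.

\begin{cor}\label{hilb}
Let $r\ge3$, $g\ge2$ and $\alpha=g-d+r\ge1$. Let $k_0$ be the least integer not smaller than the right side of \eqref{hyp}.
\begin{enumerate}
\item[(i)] Let $C$ be any curve of genus $g$ and gonality at least $k_0$. The linearly normal curves in $\h{H}_{d,g,r}$ isomorphic to $C$ form an irreducible family of dimension $\rho+\dim\PP\mathrm{GL}(r+1)$, or there are none. If $r\ge\alpha+3$, the family is non-empty.
\item[(ii)] Every component of $\HL$ other than the principal one consists of curves of gonality less than $k_0$. There is no such component if $g\ge3k_0$.
\end{enumerate}
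\end{cor}

\begin{proof}
(i) The linearly normal embeddings of $C$ form a $\PP\mathrm{GL}(r+1)$-bundle over the very ample locus in $W^r_d\setminus W^{r+1}_d$. This bundle maps onto the family in question with finite fibres. Now apply Theorem \ref{bn}.

(ii) Suppose that the general curve of a component has gonality at least $k_0$. By (i) and the lower bound on its dimension, the component dominates $\h{M}_g$. This proves the first statement.

The curves of gonality less than $k_0$ have at most $2g+2k_0-7$ moduli. So for a non-principal component
$$4g-3-(r+1)\alpha\le(2g+2k_0-7)+g .$$
Since $(r+1)\alpha\le k_0$, this forces $g<3k_0$.
\end{proof}

\begin{rmk}\label{sharp}
Let $M$ be a pencil of degree $k$ on $C$.
\begin{enumerate}
\item[(i)] Take $d=g-1$ and $g\ge2k+2$. The loci where $L-M$ and $K_C-L-M$ are effective both have codimension $k+1$. They meet, because their classes are positive multiples of a power of the theta class. Their intersection lies in $P_2$. So $\codim P_n\le2k+2$ for all $n\ge2$, and no lower bound in terms of $k$ alone can be better than linear.
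\item[(ii)] Let $\alpha\ge2$, $\rho\ge0$ and $k\le r+1$. The line bundles $K_C-(\alpha-1)M-D$ of degree $d$, with $D$ effective, form a subvariety of $W^r_d$ of dimension
$$\rho+(\alpha-1)(r+2-k)>\rho .$$
For $\alpha=3$ these are the series behind the components $\h{H}_{k,\delta}$ of \cite{K2}. Thus $k\ge r+2$ is necessary for the conclusion of Theorem \ref{bn}, while $k\ge A'\alpha^2(r+1)$ is sufficient.
\item[(iii)] Let a K3 surface have Picard group generated by an ample class. Lazarsfeld \cite{La} proved that every smooth curve in that class is Brill--Noether general, and that the general one satisfies the Gieseker--Petri theorem. By Theorem \ref{petri}(iii), every smooth one satisfies it outside codimension $g/A$.
\end{enumerate}
\end{rmk}

\end{document}
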